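# The Derrida–Retaux conjecture without exact solvability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Derrida–Retaux conjecture, $\log F(p)\sim -K(p-p_c)^{-1/2}$, for the recursion $X_{n+1}=(X_n^{(1)}+\dots+X_n^{(R)}-Z)_+$. The offspring number $R$ may be, for instance, deterministic, geometric or Poisson. The variable $Z>0$ needs only a logarithmic moment. The initial law, lattice or not, needs only an exponentially tilted third moment. The conjecture was previously known for exactly solvable families. For the original model we also compute $K$ in closed form.

## 1. Introduction

Let $R$ be a $\mathbb Z_+$-valued random variable with mean $m\in(1,\infty)$ and generating function $\Phi(s)=\mathbb Es^R$. Let $Z>0$ be a random variable and $\nu$ a probability measure on $(0,\infty)$. Consider
$$X_0\sim(1-p)\delta_0+p\nu,\qquad X_{n+1}\overset{d}{=}(S_n-Z)_+,\qquad S_n=X_n^{(1)}+\dots+X_n^{(R)},\tag{1}$$
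where the $X_n^{(i)}$ are copies of $X_n$ and all variables are independent. The free energy is the decreasing limit $F(p)=\lim m^{-n}\mathbb EX_n$, and $p_c=\inf\{p:F(p)>0\}$. We call the case $R=m$, $Z=1$, $\nu$ integer-valued the *classical model*. For it, Derrida and Retaux [DR] conjectured that
$$F(p)=\exp\Big(-\frac{K+o(1)}{\sqrt{p-p_c}}\Big),\qquad p\downarrow p_c,\tag{2}$$
for some $K\in(0,\infty)$.

### Previous results

- Alsmeyer, Hu and Mallein [AHM] proved (2) when $R$ is geometric, $\mathbb E\log_+Z<\infty$, and either $\nu$ is exponential, or $\nu$ is geometric and $Z$ is integer-valued. In these cases the law of $X_n$ stays in a two-parameter family. Hu, Mallein and Pain [HMP] had treated a solvable continuous-time model.
- For the classical model, Collet, Eckmann, Glaser and Martin [CEGM] found $p_c$. Chen, Dagard, Derrida, Hu, Lifshits and Shi [CDDHLS] proved the weaker statement $-\log F(p)=(p-p_c)^{-1/2+o(1)}$ when $\int x^3m^x\,d\nu<\infty$. They also showed that the exponent can change without this condition.
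- For general $R$, $Z$ or real-valued $\nu$, no formula for $p_c$ is known; see [DS, KL]. Hu and Shi [HS] obtained exponents in cases where $p_c=0$.

To my knowledge, (2) was open outside the solvable families, and in particular for the classical model.

### New results

Throughout we assume

**(H)** The set $\{s>0:\Phi(s)<\infty\}$ is open, and $\mathbb E\log_+Z<\infty$.

The first condition holds for bounded, Poisson and geometric $R$. Define $\theta,v,b>0$ by
$$m\,\mathbb Ee^{-\theta Z}=1,\qquad v=m\,\mathbb E[Ze^{-\theta Z}],\qquad b=\frac{\mathbb E[R(R-1)]}{2m},$$
and put $\Pi_n=\prod_{j<n}m^{-1}\Phi'(\mathbb Ee^{\theta X_j})$.

**Theorem 1.** *Assume $\int x^3e^{\theta x}\,d\nu<\infty$ and $F(1)>0$. Then $0<p_c<1$. At $p=p_c$ the limits*
$$\beta=\lim_n\Pi_n^{-1}\,\partial_p\mathbb E[X_ne^{\theta X_n}],\qquad \gamma=\lim_n\Pi_n^{-1}\,\mathbb E[X_n^3e^{\theta X_n}]$$
*exist in $(0,\infty)$, and (2) holds with*
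$$K=\frac{\pi\log m}{v}\sqrt{\frac{2\gamma}{3\beta}}.$$
*Moreover, $\mathbb Ee^{\theta X_n}-1\sim1/(bn)$ at $p=p_c$.*

The last assertion proves the prediction $\mathbb E2^{X_n}-1\sim2/n$ for the binary model, where only the order of magnitude was known [CDHLS, DS].

**Theorem 2.** *In the classical model, assume $\nu\ne\delta_1$ and $\int x^3m^x\,d\nu<\infty$. Then (2) holds with*
$$K=\frac{\pi\log m}{m-1}\sqrt{\frac{2p_c\Gamma}{3}},\qquad \Gamma=\mathbb E_{p_c}\big[((m-1)X_0-1)^2((m-1)X_0+m)\,m^{X_0}\big].$$
*For $m=2$ and $\nu=\delta_2$, where $p_c=1/5$, this gives $K=\frac{4\pi}{5}\log2$.*

**Theorem 3.** *If $z\int e^{(\theta-z)x}\,d\nu\to c_0\in(0,\infty)$ as $z\downarrow0$, then $p_c=0$ and (2) holds with $K=\pi\log m/\sqrt{2bvc_0}$.*

Theorems 1 and 3 contain the free-energy asymptotics of [AHM] for both solvable families. They correspond to the cases $v_0<0$ and $v_0=0$ of that paper.

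### Method and credits

Sections 3 and 4 replace the exact conservation law of the classical model by approximate ones. Section 5 shows that, on the time scale $(p-p_c)^{-1/2}$, every limit point solves a Riccati equation, and identifies it by Liouville's theorem. Section 6 shows that the blow-up time of the limit determines $F$.

The limit equation and its trigonometric solution were found heuristically in [DR]; see also [CDDS]. The use of $\Pi_n$, of third moments, and of generating functions at distance $1/n$ from the critical exponent comes from [CEGM, CDHLS, CDDHLS]. The limit equation is the Laplace transform of Simon's $A$-equation from inverse spectral theory [S]. Our identification argument is in the spirit of Bennewitz's proof of the Borg–Marchenko theorem [B].

## 2. Preliminaries

Multiplying $X_n$ and $Z$ by $\theta$ does not affect Theorems 1 and 3, so **we assume $\theta=1$**, except in the proof of Theorem 2. Positive constants $c,C$ may change from line to line and do not depend on $n$ or $p$. We write $\asymp$ for two-sided bounds up to such constants.

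Let $(\xi_k)$ be the random walk with step law $me^{-x}\mathbb P(Z\in dx)$. Its step has mean $v$ and moment generating function $\omega(z)=m\,\mathbb Ee^{-(1-z)Z}$, for $\operatorname{Re}z<1$. Put
$$f_n(y)=e^y\,\mathbb P(X_n>y),\qquad w_n(x,y)=\int_x^yf_n.$$

### Lower bounds on the free energy

The constants in the next two lemmas depend only on the laws of $R$ and $Z$.

**Lemma 1.** *There is $a_*$ such that $\mathbb EX_n\ge a_*$ implies $F\ge m^{-n}$.*

*Proof.* Let $\eta(a)=\mathbb E[1\wedge(Z/a)]$. By Jensen's inequality,
$$\mathbb EX_{n+1}=m\mathbb EX_n-\mathbb E[S_n\wedge Z]\ge m\mathbb EX_n\,(1-\eta(\mathbb EX_n)).$$
By (H) we can choose $a_*\ge2$ with $\sum_{j\ge0}\eta(a_*m^{j/2})\le\min(\frac12,1-m^{-1/2})$. Induction gives $\mathbb EX_{n+j}\ge a_*m^{j/2}$, and then $m^{-j}\mathbb EX_{n+j}\ge a_*/2\ge1$. ∎

**Lemma 2.** *There is $A$ such that, for all $n$ and $x>0$, $x\,w_n(x,2x)\ge A$ implies $F\ge m^{-n-4x/v}$.*

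*Proof.* We claim that there are $x_0,c_1>0$ with the following property. If $x\ge x_0$ and $\mathbb EX_j\le a_*$ for $n\le j\le n+2x/v$, then for some $n'\in[n,n+2x/v]$ and $x'\in(0,x/2]$,
$$x'w_{n'}(x',2x')\ge c_1\big(x\,w_n(x,2x)\big)^2.\tag{3}$$
Given this, take $A>\max(1/c_1,x_0e^{2x_0})$. If $\mathbb EX_j\le a_*$ for all $j\in[n,n+4x/v]$, we can iterate (3) until $x'<x_0$. Then $A\le x'w_{n'}(x',2x')\le x_0e^{2x_0}$, a contradiction. So Lemma 1 applies at some $j\le n+4x/v$.

To prove the claim, let $x_0$ be large and $h=x/16$. For $j$ in the given range, $\mathbb P(X_j>h)\le a_*/h\le\frac12$. With $X,X'$ independent copies of $X_j$, put
$$g_j(y)=e^y\,\mathbb P(X+X'>y,\ X\wedge X'>h).$$
Let $y\ge h$ and $G=\mathbb P(X>y)$. Some summand of $S_j$ exceeds $y$ with probability $1-\Phi(1-G)\ge mG(1-bG)$. The probability that none does, but $R\ge2$ and the first two have sum above $y$, is at least $c(e^{-y}g_j(y)-2Ga_*/h)$. Subtracting $Z$, we obtain
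$$f_{j+1}(y)\ge(1-C/h)\,\mathbb Ef_j(y+\xi_1)+c\,\mathbb Eg_j(y+\xi_1),\qquad y\ge h.$$
Hence, for $k\le2x/v$ and $y\ge h$,
$$f_{n+k}(y)\ge c\,\mathbb Ef_n(y+\xi_k)+c\sum_{j<k}\mathbb Eg_{n+j}(y+\xi_{k-j}).\tag{4}$$
For all these $k$, Chebyshev's inequality gives $\mathbb P(|\xi_k-vk|\le h)\ge\frac12$.

Write $w=w_n(x,2x)$ and choose $y_0\in[x,2x-h]$ with $w_n(y_0,y_0+h)\ge w/16$. The set $I=\{j:3h\le y_0-vj\le4h\}$ has at least $ch$ elements. For $j\in I$, the first term of (4) gives $w_{n+j}(2h,6h)\ge cw$. If $Y,Y'$ are independent copies of $X_{n+j}\wedge6h$, then
$$\int_{4h}^{12h}g_{n+j}\ge\mathbb E[e^{Y+Y'}-e^{4h};\,Y\wedge Y'>2h]\ge\big(\mathbb E(e^Y-e^{2h})_+\big)^2=w_{n+j}(2h,6h)^2.$$
Take $k=1+\max I\le2x/v$. For $j\in I$ we have $\mathbb P(\xi_{k-j}\le3h)\ge\frac12$. The second term of (4) therefore gives $w_{n+k}(h,16h)\ge chw^2$. So (3) holds for one of $x'=h,2h,4h,8h$. ∎

### Recursions for tilted moments

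Write $\lambda=1-z$ and
$$L_n(z)=\mathbb Ee^{\lambda X_n}-1=\lambda\int_0^\infty e^{-zx}f_n(x)\,dx.$$
Let $M_n(z),V_n(z),T_n(z)$ denote $\mathbb E[X_n^je^{\lambda X_n}]=(-1)^jL_n^{(j)}(z)$ for $j=1,2,3$. **We omit the argument when $z=0$.** Since $e^x-1\le xe^x\le(1+x)(e^x-1)$, the Cauchy–Schwarz inequality gives
$$L_n\le M_n,\qquad M_n^2\le L_n(M_n+V_n),\qquad V_n^2\le M_nT_n.\tag{5}$$

Let $\Psi(u)=(\Phi(1+u)-1)/m=u+bu^2+\cdots$. Its Taylor coefficients are nonnegative. From (1),
$$L_{n+1}(z)=\omega(z)\Psi(L_n(z))-r_n(z),\tag{6}$$
$$r_n(z)=\mathbb E\big[e^{-\lambda(Z-S_n)_+}-e^{-\lambda Z}\big]=\int_0^\infty\lambda e^{-\lambda y}\,\mathbb P(Z-S_n<y<Z)\,dy.\tag{7}$$
This holds in $[0,\infty]$ for real $z<1$, and for complex $z$ whenever both sides are finite at $\operatorname{Re}z$. The function $r_n$ is holomorphic and bounded by $2$ on $\operatorname{Re}z<1$.

Put $q_n=r_n(0)$. Then $q_n\ge\mathbb E[e^{-Z}(S_n\wedge Z)]\ge c\,\mathbb E[S_n\wedge1]$. Also $|r_n(z)|\le3\,\mathbb E[S_n\wedge1]$ for $|z|\le\frac12$. By Cauchy's estimates,
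$$|r_n^{(j)}(z)|\le Cq_n\qquad(|z|\le\tfrac14,\ j\le3).\tag{8}$$

Let $\rho_n(z)=\omega(z)\Psi'(L_n(z))$. Then $\Pi_n=\prod_{j<n}\rho_j$, $\rho_n\ge1+2bL_n$, and
$$L_{n+1}\le\rho_nL_n-bL_n^2-q_n.\tag{9}$$
The identity $(S-Z)_+=S-S\wedge Z$ gives
$$M_{n+1}(z)=\rho_n(z)M_n(z)-\chi_n(z),\qquad\chi_n(z)=\mathbb E\big[(S_n\wedge Z)e^{\lambda(S_n-Z)}\big].\tag{10}$$
The function $s\mapsto\mathbb E[(s\wedge Z)e^{\lambda(s-Z)}]$ vanishes at $0$ and has derivative
$$e^{\lambda s}\,\mathbb E\big[e^{-\lambda Z}(1_{Z>s}+\lambda(s\wedge Z))\big]\asymp e^{\lambda s},$$
locally uniformly in $\lambda>0$. So $\chi_n(z)\asymp\Psi(L_n(z))$. The same comparison holds for the increments of these two quantities when $p$ increases, because $S_n$ is stochastically increasing in $p$.

Put $\sigma=v/(2b)$ and $D_n=M_n-\sigma$. Differentiating (6) gives
$$D_{n+1}=\rho_nD_n+H(L_n)+r_n'(0),\qquad H(u)=\sigma(\Psi'(u)-1)-v\Psi(u).\tag{11}$$
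By the choice of $\sigma$, $H(0)=H'(0)=0$.

Suppose now that $M_n\le C$, $T_n<\infty$, and $L_n$ stays in a compact set on which $\Psi$ is finite. Let $\operatorname{Re}z\ge0$ and $|z|\le\frac14$. Further differentiation gives $V_{n+1}\le\rho_nV_n+C$ and
$$T_{n+1}(z)=\rho_n(z)T_n(z)+3V_n(z)\big[\omega(z)\Psi''(L_n(z))M_n(z)-\omega'(z)\Psi'(L_n(z))\big]+O(1).$$
We have $|L_n(z)-L_n|\le|z|M_n$ and $|M_n(z)-M_n|\le|z|V_n$. So the bracket is $O(|D_n|+L_n+|z|(1+V_n))$, and $\rho_n(z)=\rho_n+O(|z|)$. With (5) this yields
$$|T_{n+1}(z)-\rho_nT_n(z)|\le C\big(1+(|D_n|+L_n)\sqrt{T_n}+|z|T_n\big).\tag{12}$$

**Lemma 3.** *There is $\eta_0>0$ such that $M_n\le\eta_0$ for some $n$ implies $F=0$.*

*Proof.* If $M_n\le\eta_0$ with $\eta_0$ small, then (10) gives $M_{n+1}\le M_n+(CM_n-c)L_n\le M_n$. So $\mathbb EX_j\le M_j\le\eta_0$ for all $j\ge n$. ∎

## 3. The critical system

Assume the hypotheses of Theorem 1. By Lemma 1, $F(p)>0$ if and only if $\mathbb EX_n>a_*$ for some $n$. Since $\mathbb EX_n$ is continuous in $p$, the set $\{F>0\}$ is open in $[0,1]$. Together with Lemma 3, this gives $0<p_c<1$ and $F(p_c)=0$.

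In this section $p=p_c$. Lemma 2, summed over dyadic intervals, gives $L_n\le e+2A$. By (6) and (H), there is $\eta>0$ such that
$$L_*:=\sup_nL_n\quad\text{satisfies}\quad\Psi(L_*+\eta)<\infty.\tag{13}$$

We will need regularity in $p$ at fixed $n$. For $|z|\le\frac14$, each $r_n^{(j)}(z)$ is the expectation of a bounded function of a marked Galton–Watson tree of height $n+1$. Given the tree, this is a polynomial in $p$ whose derivative is at most $C$ times the number of leaves in absolute value. The number of leaves has finite mean. So $r_n^{(j)}(z)$ is $C^1$ in $p$ and jointly continuous in $(p,z)$. By induction from (6) and (13), $L_n$ and $M_n$ are $C^1$ in $p$ near $p_c$, and $T_n(z)$ is jointly continuous at $(p_c,0)$ within $\operatorname{Re}z\ge0$.

**Proposition 4.** *At $p=p_c$,*
$$|D_n|\le CL_n\le\frac{C}{n+1},\qquad M_n\asymp1,\qquad\Pi_n\asymp(n+1)^2,\qquad\frac{T_n}{\Pi_n}\to\gamma\in(0,\infty).$$

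*Proof.* **Step 1: $|D_n|\le BL_n$ for a constant $B$.**

Fix $z\in(0,\frac14]$. Put $\ell_n=L_n(z)$ and $d_n=(L_n-\ell_n)/z$. Let $\bar\rho_n$ be the mean of $\Psi'$ over $[\ell_n,L_n]$. Positivity of the coefficients of $\Psi$ gives
$$\bar\rho_n\ge1+b(L_n+\ell_n),\qquad\bar\rho_nL_n-\Psi(L_n)\ge b\ell_n^2.$$
In particular $\sigma(\bar\rho_n-1)\ge v\ell_n$. Hence, by (6) and (8),
$$d_{n+1}-\sigma\ge\bar\rho_n(d_n-\sigma)-C(\ell_n^2+z\ell_n+q_n),$$
$$L_{n+1}+z\le\bar\rho_n(L_n+z)-(b\ell_n^2+bz\ell_n+q_n).$$
For a large $B$ independent of $z$, the sequence $\alpha_n=d_n-\sigma-B(L_n+z)$ therefore satisfies $\alpha_{n+1}\ge\bar\rho_n\alpha_n$.

Suppose $\alpha_n>0$. Then for all $j\ge n$ we have $L_j\ge zd_j>z\sigma$, so $\bar\rho_j\ge1+bz\sigma$ and $\alpha_j\to\infty$. This contradicts $d_j\le L_*/z$. So $\alpha_n\le0$, and letting $z\to0$ gives $D_n\le BL_n$. In particular $M_n$ is bounded.

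For the other bound, (8), (9) and (11) show that, for large $B$, the sequence $\alpha_n'=D_n+BL_n$ satisfies $\alpha'_{n+1}\le\rho_n\alpha'_n$. Suppose $\alpha'_n<0$ for some $n$. Since $\alpha'_j\ge-\sigma$, the products $\Pi_j$ are bounded. Then $\sum L_j<\infty$ and $V_j\le C(j+1)$. By (5), $M_j^2\le C(j+1)L_j$, so $\liminf M_j=0$. Thus $M_j<\eta_0$ for some $j$, and this persists for some $p>p_c$. That contradicts Lemma 3.

Finally, $\sigma\le M_n+BL_n\le(1+B)M_n$, so $M_n\asymp1$.

**Step 2: $\inf_nL_n=0$.**

For real $z\le0$ let $g(z)=\sup_nL_n(z)$, and let $z_*=\inf\{z\le0:g(z)<\infty\}$. When $g(z)$ is finite, (6) gives $\omega(z)\Psi(g(z))\le g(z)+2$. Since $\omega(z)\ge e^{vz}$, this implies $g(z)\le Ce^{v|z|}$.

If $z_*=-\infty$, it follows that $X_n\le v$ almost surely for all $n$. The law of $X_n$ at $p=1$ is absolutely continuous with respect to its law at $p_c$, so $F(1)=0$, which is excluded. Hence $z_*$ is finite. By monotone convergence, $g(z_*)$ and $\Psi(g(z_*))$ are finite.

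Suppose $\inf L_n>0$. Since $M_n$ is bounded, $\inf_nL_n(z_1)>0$ for some $z_1\in(0,\frac14)$. Uniformly in $n$ and $z\in(z_*,z_1]$,
$$\chi_n(z)\asymp1,\qquad\rho_n(z)\asymp1,\qquad-\partial_z\log\rho_n(z)\ge cM_n(z)-C.$$
Fix a small $h>0$ and put $y_n=M_n(z_*+2h)$. Then $y_n\le C/h$. By (10), $y_n\ge c$ and $y_{n+1}\le\rho_n(z_*+2h)\,y_ne^{-c/y_n}$. So for $z\in[z_*,z_*+h]$,
$$\log\rho_n(z)\ge\log\frac{y_{n+1}}{y_n}+\frac c{y_n}+chy_n-Ch\ge\log\frac{y_{n+1}}{y_n}+2c\sqrt h-Ch,$$
with $c,C$ independent of $h$. For $h$ small there is therefore $c'>0$ such that
$$\prod_{j=n}^{n+k}\rho_j(z)\ge c'e^{c'k}\qquad(n,k\ge0,\ z\in[z_*,z_*+h]).\tag{14}$$
For $z\in(z_*,z_*+h]$ the sequence $M_n(z)$ is bounded, so (10) can be solved backwards:
$$M_n(z)=\sum_{k\ge0}\chi_{n+k}(z)\Big/\prod_{j=n}^{n+k}\rho_j(z)\le C.$$
Thus $z\mapsto(L_n(z))_n$ is continuous from $[z_*,z_*+h]$ to $\ell^\infty$.

By (H), the map
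$$(z,u)\mapsto\big(u_{n+1}-\omega(z)\Psi(u_n)+r_n(z)\big)_{n\ge0}\in\ell^\infty$$
is holomorphic near $(z_*,(L_n(z_*))_n)\in\mathbb C\times\ell^\infty$. Its derivative in $u$ is $(u_n)\mapsto(u_{n+1}-\rho_n(z_*)u_n)$. This is invertible on $\ell^\infty$, by (14) and the same backward summation. The implicit function theorem extends $(L_n(z))_n$ holomorphically, with values in $\ell^\infty$, to a disc around $z_*$.

By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence. So every $L_n(z)$ converges in that disc and equals its extension. This contradicts the definition of $z_*$.

**Step 3: growth rates.**

Let $Y_n=1+T_n$. By (5) and Step 1, $L_n\sqrt{Y_n}\ge c$. So (12) gives $|Y_{n+1}-\rho_nY_n|\le CL_n\sqrt{Y_n}$, and therefore
$$\Big|\sqrt{Y_{n+1}/\Pi_{n+1}}-\sqrt{Y_n/\Pi_n}\Big|\le CL_n\Pi_{n+1}^{-1/2}\le C\big(\Pi_n^{-1/2}-\Pi_{n+1}^{-1/2}\big).\tag{15}$$
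Hence $Y_n/\Pi_n$ has a finite limit $\gamma$, and $\sqrt{Y_n}=\sqrt{\gamma\Pi_n}+O(1)$. By Step 2 and $L_n\sqrt{Y_n}\ge c$, the sequence $Y_n$ is unbounded. So $\gamma>0$ and $\Pi_n\to\infty$. Moreover $L_n\ge c\,\Pi_n^{-1/2}$, which gives $\sqrt{\Pi_{n+1}}-\sqrt{\Pi_n}\ge c$. Thus $\Pi_n\ge c(n+1)^2$.

For $k\le n$ and $z\in[0,\frac14]$, (12) and the last inequality in (15) give
$$|T_n(z)/\Pi_n-T_k(z)/\Pi_k|\le C\,\Pi_k^{-1/2}+Cnz.$$
Fix $k$ large and take $z=s/n$ with $s>0$ small. Then $T_n(z)\ge\gamma\Pi_n/2$ for large $n$. Since $T_n(z)\le M_n/z^2$, we get $\Pi_n\le C(n+1)^2$.

Finally, $L_j/\Pi_j$ is nonincreasing by (9), and $2bL_j/\Pi_{j+1}\le\Pi_j^{-1}-\Pi_{j+1}^{-1}$. Summing over $n/2\le j\le n$ gives $L_n\le C/(n+1)$. ∎

## 4. The nearly critical system

Let $\varepsilon=N^{-2}$, with $N$ large. Hats denote quantities at $p=p_c+\varepsilon$. Quantities without hats are taken at $p_c$, and $\Delta$ denotes the difference, as in $\Delta L_n=\hat L_n-L_n$. We often use that $\Delta\mathbb Eg(X_n)\ge0$ for nondecreasing $g$.

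**Proposition 5.** *The limit $\beta$ exists in $(0,\infty)$. There is $t_0>0$ such that, for $n\le t_0N$,*
$$\hat\Pi_n\asymp(n+1)^2,\qquad\hat L_n\le\frac C{n+1},\qquad\hat M_n\le C,\qquad\Delta L_n\le C\varepsilon(n+1).\tag{16}$$
*For fixed $t\in(0,t_0]$ and $Y>0$, with $n=\lfloor tN\rfloor$,*
$$\lim_N\frac{N^2\hat D_n}{\hat\Pi_n}=\beta,\qquad\limsup_N\sup_{\operatorname{Re}z\ge0,\ |z|\le Y/N}\Big|\frac{\hat T_n(z)}{\hat\Pi_n}-\gamma\Big|\le C(1+Y)t.\tag{17}$$
*The critical system also satisfies (16) and (17), with $0$ in place of $\beta$.*

*Proof.* Call $n$ *good* if $\sum_{j\le n}\Delta L_j\le\eta$, with $\eta$ from (13). If $n$ is good, then $\Delta\rho_j\le C\Delta L_j$ for $j\le n$. Hence $\hat\Pi_j\asymp(j+1)^2$ for $j\le n+1$. The last argument of Section 3 then gives $\hat L_j\le C/(j+1)$ for $j\le n$. Put
$$x_n=\Delta L_n/\hat\Pi_n,\qquad y_n=\Delta M_n/\hat\Pi_n.$$

**Step 1: the variation of $y_n$.** Let $n$ be good. By (6) and convexity of $\Psi$,
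$$x_n-x_{n+1}\ge\Delta q_n/\hat\Pi_{n+1}\ge0.$$
By (11) and Proposition 4,
$$\Delta M_{n+1}=\hat\rho_n\Delta M_n+O\big(\Delta L_n/(n+1)\big)+\Delta r_n'(0).$$
Let $\phi(y)=\Delta\mathbb P(Z-S_n<y<Z)\ge0$. By (7), $\Delta q_n=\int e^{-y}\phi$ and $\Delta r_n'(0)=\int(y-1)e^{-y}\phi$, with integrals over $(0,\infty)$. Also $\int\phi=\Delta\mathbb E[S_n\wedge Z]\le m\Delta L_n$. Splitting the integral at $y=2\log(n+2)$ gives
$$|\Delta r_n'(0)|\le2\log(n+2)\,\Delta q_n+C\Delta L_n/(n+1).$$
So $|y_{n+1}-y_n|\le C\log(n+2)(x_n-x_{n+1})+Cx_n/(n+1)$. Summing,
$$|y_k-y_n|\le Cx_n\log(n+2)\qquad(1\le n\le k\le2n,\ k\text{ good}).\tag{18}$$

**Step 2: for good $n\ge1$,**
$$x_n\le\frac Cn\max_{n/2\le j\le n}y_j.\tag{19}$$
For bounded $n$ this follows from $\Delta L_n\le\Delta M_n$. For large $n$, let $z=\Lambda/n\le\frac14$, where $\Lambda$ is a large constant, and let $n/2\le j\le n$. Since $(1+x)e^{-zx}\le1/z$, we have $M_j(z)\le L_j/z\le C/\Lambda$. By (10),
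$$\Delta M_{j+1}(z)=\hat\rho_j(z)\Delta M_j(z)+M_j(z)\Delta\rho_j(z)-\Delta\chi_j(z).$$
Here $\Delta\rho_j(z)\le C\Delta L_j(z)$ and $\Delta\chi_j(z)\ge c\Delta L_j(z)$, with constants independent of $\Lambda$. Fixing $\Lambda$ large enough, we get
$$c\,\Delta L_j(z)\le(1+C/n)\Delta M_j(z)-\Delta M_{j+1}(z).$$
Stochastic monotonicity gives $0\le\Delta M_j(s)\le\Delta M_j$ for $s\in[0,z]$. Hence also $\Delta L_j\le\Delta L_j(z)+z\Delta M_j$. Summing over $j$ yields $\sum_j\Delta L_j\le C\max_j\Delta M_j$. Since $x_j\ge x_n$ and $\hat\Pi_j\asymp n^2$, (19) follows.

**Step 3: existence of $\beta$.** Combining (18) and (19),
$$|y_k-y_n|\le\frac{C\log(n+2)}n\max_{n/2\le j\le n}y_j\qquad(1\le n\le k\le2n,\ k\text{ good}).\tag{20}$$
We have $y_0,y_1\le C\varepsilon$. Iterating (20) over dyadic blocks gives $y_k\le C\varepsilon$ for all good $k$, and then
$$|y_k-y_n|\le C\varepsilon\,\frac{\log(n+2)}n\qquad(1\le n\le k,\ k\text{ good}).\tag{21}$$
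By (19), $\Delta L_n\le C\varepsilon(n+1)$ for good $n$, and $\Delta L_{n+1}\le\hat\rho_n\Delta L_n$. So $\sum_{j\le n+1}\Delta L_j\le C\varepsilon(n+1)^2$. By induction, every $n\le t_0N$ is good if $t_0$ is small.

For fixed $n$, $y_n/\varepsilon\to\beta_n:=\partial_pM_n/\Pi_n$. By (21), $\beta_n$ has a finite limit $\beta$, and $y_{\lfloor tN\rfloor}/\varepsilon\to\beta$. Since $\hat D_n=D_n+y_n\hat\Pi_n$, we obtain (16), the first half of (17), and
$$|\hat D_n|\le C\big((n+1)^{-1}+\varepsilon(n+1)^2\big).$$

**Step 4: $\beta>0$.** We claim that, for $a\in[0,1]$ and convex nondecreasing $g$ with $g(0)=0$,
$$\mathbb E_{ap}\,g(X_n)\le a\,\mathbb E_p\,g(X_n).$$
This is clear for $n=0$. At step $n$ it says that $X_n$ at parameter $ap$ is dominated, in the increasing convex order, by $IX_n$ at parameter $p$, where $I$ is an independent Bernoulli$(a)$ variable. This order is preserved by independent sums. Using $g(ts)\le tg(s)$ for $t\in[0,1]$, we get
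$$\mathbb E_{ap}\,g(S_n)\le\mathbb E_p\,g\Big(\sum_{i\le R}I_iX_n^{(i)}\Big)\le a\,\mathbb E_p\,g(S_n).$$
Applying this to $s\mapsto\mathbb Eg((s-Z)_+)$ completes the induction.

Thus $M_n/p$ is nondecreasing in $p$. So $\partial_pM_n\ge M_n/p_c\ge c$, and $\beta_n\ge c(n+1)^{-2}$.

Suppose $\beta=0$ and put $\beta_n^*=\sup_{j\ge n}\beta_j$. The sequence $(\beta_n)$ satisfies (20) for all $1\le n\le k\le2n$. Summing over dyadic blocks gives $\beta_{2n}^*\le Cn^{-1}\log(n+2)\,\beta_n^*\le\beta_n^*/8$ for large $n$. Then $\beta_n=O(n^{-3})$, a contradiction.

**Step 5: third moments.** Let $s_n=\hat T_n/\hat\Pi_n$. By (12), for $n\le t_0N$,
$$|s_{n+1}-s_n|\le C\big((n+1)^{-2}+\varepsilon(n+1)\big)(1+s_n).$$
So $s_n\le C$. Using (12) again, for $1\le k\le n\le t_0N$,
$$|\hat T_n(z)/\hat\Pi_n-\hat T_k(z)/\hat\Pi_k|\le C(k^{-1}+\varepsilon n^2+n|z|).$$
Let $N\to\infty$ and then $k\to\infty$ to get the second half of (17). This step and Proposition 4 also prove the assertion about the critical system. ∎

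## 5. The scaling limit

For any family of systems indexed by $N\to\infty$, with the same $R$ and $Z$, put $n=\lfloor tN\rfloor$ and
$$u_N(t,\zeta)=bN\,L_n\Big(\frac{2\zeta}{vN}\Big)=\Big(1-\frac{2\zeta}{vN}\Big)\int_0^\infty e^{-2\zeta x}\mu_t^N(dx),\qquad\mu_t^N(dx)=bvN^2f_n(vNx)\,dx.$$

**Lemma 6.** *Suppose that, for some real $\zeta_0\ge0$, $u_N(t,\zeta_0)\le C$ on a compact time interval. Then every sequence of values of $N$ has a subsequence along which $u_N(t,\zeta)$ converges for all $t$ in the interval and all $\operatorname{Re}\zeta>\zeta_0$. The limit is $u(t,\zeta)=\int_{[0,\infty)}e^{-2\zeta x}\mu_t(dx)$ with $\mu_t\ge0$, and*
$$u(t,\zeta)-u(s,\zeta)=\int_s^t\big(2\zeta u+u^2\big)(r,\zeta)\,dr-Q(t)+Q(s),\tag{22}$$
*where $Q$ is nondecreasing and independent of $\zeta$.*

*Proof.* The $u_N$ are bounded locally uniformly on $\operatorname{Re}\zeta\ge\zeta_0$. By (6) and (8), the increment of $u_N$ in one step is
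$$N^{-1}(2\zeta u_N+u_N^2)-bNq_n\big(1+O(N^{-1})\big)+O(N^{-2}).$$
Summing at $\zeta=\zeta_0$ shows that the partial sums $Q_N(t)$ of $bNq_n$ over the interval are bounded. So $u_N+Q_N$ is Lipschitz in $t$ up to an error $O(1/N)$. The theorems of Helly, Arzelà–Ascoli and Montel give a convergent subsequence. The continuity theorem for Laplace transforms gives $\mu_t$, and bounded convergence gives (22). ∎

Since $u+Q$ is continuous in $t$ and $Q$ is monotone, we have the following fact.

($*$) If $u(\cdot,\zeta)$ agrees almost everywhere with a continuous function, then it agrees with it at every interior time.

For $\kappa>0$ and $0<t<\pi/\kappa$, let
$$U(t,\zeta)=\frac{\kappa^2}{\sin^2(\kappa t)\,(\zeta+\kappa\cot\kappa t)},\qquad\mu_t^*(dx)=\frac{2\kappa^2}{\sin^2\kappa t}\,e^{-2\kappa x\cot\kappa t}\,dx.\tag{23}$$
For large $\operatorname{Re}\zeta$ we have $U(t,\zeta)=\int e^{-2\zeta x}\mu_t^*(dx)$. Direct differentiation shows that $U$ solves (22) with $Q'=2\kappa^2/\sin^2\kappa t$. For $\kappa=0$ set $U(t,\zeta)=1/(t(1+t\zeta))$.

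**Proposition 7.** *For $p=p_c+N^{-2}$, we have $u_N(t,\zeta)\to U(t,\zeta)$ for $0<t<t_0$ and $\operatorname{Re}\zeta\ge0$, with $\kappa^2=3v^2\beta/(2\gamma)$. For $p=p_c$ the same holds with $\kappa=0$.*

*Proof.* We drop the hats. By (16), $u_N(t,0)\le C/t$, and $|\partial_\zeta u_N|\le M_n/\sigma\le C$ on $\operatorname{Re}\zeta\ge0$. Take a subsequential limit $u$ on $(0,t_0]$, by Lemma 6 and a diagonal argument. By the Lipschitz bound, the convergence and (22) extend to $\operatorname{Re}\zeta=0$. We have
$$|u(t,\zeta)|\le u(t,0)\le C/t,\qquad|u(t,\zeta)-u(t,0)|\le C|\zeta|.\tag{24}$$
It suffices to show that $u=U$.

**The condition at $t=0$.** Note that $\log\rho_j=2bL_j+O(L_j^2)$. So, along a further subsequence,
$$\frac{2\gamma\,\Pi_{\lfloor tN\rfloor}}{3\sigma v^2N^2}\to P(t),\qquad P(t)\asymp t^2,\qquad P'=2u(t,0)P\ \text{ a.e.},$$
with $P$ locally Lipschitz. For real $y$, Taylor's formula gives
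$$y+\operatorname{Im}u_N(t,iy)=-\frac{yD_n}\sigma+\frac{2y^3}{\sigma v^2N^2}\int_0^1(1-s)^2\operatorname{Re}T_n\Big(\frac{2isy}{vN}\Big)\,ds.$$
By (17), it follows that
$$\lim_{t\downarrow0}\frac{y+\operatorname{Im}u(t,iy)}{P(t)}=y^3-\kappa^2y.\tag{25}$$

**A conserved Wronskian.** Define
$$J(t,\zeta)=\exp\int_0^t\big(u(s,0)-u(s,\zeta)\big)\,ds.$$
This is continuous on $\operatorname{Re}\zeta\ge0$ and holomorphic in the interior. By (24), the real part of the integrand lies between $0$ and $C\min(|\zeta|,1/s)$. Hence
$$1\le|J(t,\zeta)|\le C(1+|\zeta|)^C.\tag{26}$$
For $\zeta=iy$, write $u_\pm=u(t,\pm\zeta)$, $J_\pm=J(t,\pm\zeta)$, and
$$W=2\zeta+u_+-u_-=2i\,(y+\operatorname{Im}u_+).$$
In the equation for $W$ obtained from (22), the unknown $Q$ cancels, leaving $\partial_tW=(u_++u_-)W$. Therefore $WJ_+J_-/P$ does not depend on $t$. By (25),
$$WJ_+J_-=-2\zeta(\zeta^2+\kappa^2)P(t).\tag{27}$$

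**$J$ is a polynomial in $\zeta$.** We have $\partial_t(e^{2\zeta t}J_-/J_+)=We^{2\zeta t}J_-/J_+$. Insert (27) and integrate from $0$. For imaginary $\zeta$ this gives
$$J(t,-\zeta)=J(t,\zeta)\Big[e^{-2\zeta t}-2\zeta(\zeta^2+\kappa^2)\int_0^te^{-2\zeta(t-s)}\frac{P(s)}{J(s,\zeta)^2}\,ds\Big].$$
The right side is continuous on $\operatorname{Re}\zeta\ge0$ and holomorphic in the interior. By (26) it is polynomially bounded there. So this formula continues $J(t,\cdot)$ to the left half-plane. By Morera's theorem the continuation is entire, and by Liouville's theorem it is a polynomial.

On the imaginary axis $W=2\zeta+O(1)$, so (27) gives $|J(t,iy)|^2\sim P(t)y^2$ as $y\to\infty$. Also $J(t,0)=1$, and $J\ge1$ for real $\zeta\ge0$. Hence
$$J(t,\zeta)=1+a(t)\zeta,\qquad a=\sqrt P.$$
Since $u(t,0)=a'/a$, differentiating $\log J$ gives $u(t,\zeta)=a'/(a(1+a\zeta))$ for almost every $t$. Substituting this into (27) yields $a'=1+\kappa^2a^2$.

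As $a(0+)=0$, we get $a(t)=\tan(\kappa t)/\kappa$, or $a(t)=t$ if $\kappa=0$. In particular $\kappa t_0<\pi/2$. So $u=U$ for almost every $t$, and ($*$) concludes the proof. ∎

## 6. From the scaling limit to the free energy

**Proposition 8.** *Let $\kappa>0$ and $0<t_1<\pi/\kappa$. Suppose a family of systems, with free energies $F_N$, satisfies $u_N(0,\zeta)\to U(t_1,\zeta)$ for all large real $\zeta$. Then*
$$N^{-1}\log F_N\to-t_*\log m,\qquad t_*=\pi/\kappa-t_1.$$

*Proof.* **Convergence up to $t_*$.** Fix $t_2<t_*$. Choose $\zeta_0\ge0$ so large that the hypothesis holds for $\zeta>\zeta_0$ and that $\int e^{-2\zeta_0x}\mu^*_{t_1+t}(dx)\le1$ for $t\in[0,t_2]$. Say that *convergence holds at $s$* if $u_N(s,\zeta)\to U(t_1+s,\zeta)$ for all real $\zeta>\zeta_0$. It holds at $s=0$.

Suppose it holds at some $s<t_2$, and let $\zeta_1\in(\zeta_0,\zeta_0+1)$. By (6), as long as $u_N(\cdot,\zeta_1)\le3$, it increases by at most $C/N$ per step. So there is $h>0$, independent of $s$ and $\zeta_1$, such that $u_N(\cdot,\zeta_1)\le3$ on $[s,(s+h)\wedge t_2]$ for large $N$. Take a limit $(u,\mu,Q)$ on this interval by Lemma 6.

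By (22), $\zeta\int u(r,\zeta)\,dr$ stays bounded as $\zeta\to\infty$. Hence $\mu_r(\{0\})=0$ for almost every $r$. Variation of constants in (22) gives
$$u(t,\zeta)=e^{2\zeta(t-s)}u(s,\zeta)+\int_s^te^{2\zeta(t-r)}u(r,\zeta)^2\,dr-\int_{[s,t]}e^{2\zeta(t-r)}\,dQ(r),$$
where $Q$ is extended by constants outside $[s,t]$. The last term is the Laplace transform of a measure on $(-\infty,0]$. By uniqueness of Laplace transforms, for bounded Borel sets $E\subset(0,\infty)$,
$$\mu_t(E)=\mu_s(E+t-s)+\int_s^t(\mu_r*\mu_r)(E+t-r)\,dr.$$
The measures $\mu^*_{t_1+t}$ satisfy the same equation, with the same value at $t=s$. In the norm $\|\mu\|=\int_{(0,\infty)}e^{-2(\zeta_0+1)x}|\mu|(dx)$ we therefore have
$$\|\mu_t-\mu^*_{t_1+t}\|\le C\int_s^t\|\mu_r-\mu^*_{t_1+r}\|\,dr.$$
Gronwall's lemma and ($*$) give $u(t,\cdot)=U(t_1+t,\cdot)$ at all interior times. Since $\zeta_1$ was arbitrary, convergence holds on $(s,(s+h)\wedge t_2)$. After finitely many steps it holds on $[0,t_2)$.

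Thus, for every $t<t_*$, $u_N(t,\zeta)\to U(t_1+t,\zeta)$ for large $\zeta$. In particular $\mu_t^N\to\mu^*_{t_1+t}$ vaguely.

**Upper bound.** Let $t<t_*$, $n=\lfloor tN\rfloor$ and $z=2\zeta/(vN)$, with $\zeta$ large and fixed. Then $(1-z)\mathbb EX_n\le L_n(z)\to0$. So $F_N\le m^{-n}$ for large $N$. Let $t\uparrow t_*$.

**Lower bound.** Fix $\Lambda$ with $2v\Lambda^2/b>A$. Let $t=t_*-\tau$ with $\tau>0$ small, and $n=\lfloor tN\rfloor$. By (23), the density of $\mu^*_{t_1+t}$ is at least $2/\tau^2$ on $(0,\infty)$. With $x=vN\Lambda\tau$,
$$\liminf_N\,x\,w_n(x,2x)=\frac{v\Lambda\tau}b\liminf_N\mu_t^N\big((\Lambda\tau,2\Lambda\tau)\big)\ge\frac{2v\Lambda^2}b>A.$$
Lemma 2 gives $F_N\ge m^{-n-4N\Lambda\tau}$ for large $N$. Let $\tau\downarrow0$. ∎

## 7. Proofs of the theorems

**Proof of Theorem 1.** The assertions on $p_c$, $\gamma$ and $\beta$ were proved in Sections 3 and 4. Let $p=p_c+N^{-2}$ and $t_1=t_0/2$. By Proposition 7, Proposition 8 applies to the system started from the law of $X_{\lfloor t_1N\rfloor}$. Its free energy is $m^{\lfloor t_1N\rfloor}F(p)$. Therefore
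$$N^{-1}\log F(p)\to-\frac{\pi\log m}\kappa,\qquad\kappa^2=\frac{3v^2\beta}{2\gamma}.$$
At $p=p_c$, Proposition 7 with $\zeta=0$ gives $bNL_{\lfloor t_1N\rfloor}\to1/t_1$. This means $L_n\sim1/(bn)$. ∎

**Proof of Theorem 3.** With $p=N^{-2}$, the hypothesis gives $u_N(0,\zeta)\to\kappa^2/\zeta$ for $\zeta>0$, where $\kappa^2=bvc_0/2$. This limit equals $U(\pi/(2\kappa),\zeta)$. Proposition 8 gives $\sqrt p\,\log F(p)\to-\pi\log m/(2\kappa)$. In particular $p_c=0$. ∎

**Proof of Theorem 2.** We return to the original units, so $e^\theta=m$, $v=1$ and $\rho_n=(\mathbb Em^{X_n})^{m-1}$. Since $\mathbb EX_{n+1}\ge m\mathbb EX_n-1$, we have $F(1)\ge\int x\,d\nu-1/(m-1)>0$. So Theorem 1 applies. We compute $\beta$ and $\gamma$ from two exact identities of the kind used in [CEGM, CDHLS].

Put $Y_n=(m-1)X_n-1$. If $g(-m)=m\,g(-1)$, then
$$g(Y_{n+1})\,m^{X_{n+1}}=g\big(Y_n^{(1)}+\dots+Y_n^{(m)}\big)\,m^{S_n-1},$$
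as one checks separately on $\{S_n\ge1\}$ and $\{S_n=0\}$. Both $g(y)=y$ and $g(y)=y^2(y+m+1)$ satisfy this condition.

The first choice shows that $I_n=\mathbb E[Y_nm^{X_n}]$ equals $\Pi_nI_0$. At $p_c$, $I_n$ is bounded and $\Pi_n\to\infty$, so $I_0=0$. Since $I_0$ is affine in $p$ and equals $-1$ at $p=0$, we have $I_0=(p-p_c)/p_c$. Hence $\partial_pI_n=\Pi_n/p_c$ at $p_c$. By (16), $\partial_p\mathbb Em^{X_n}=O(n)$. Therefore
$$\beta=\frac1{(m-1)p_c}.$$

At $p_c$, the variable $Y_n$ is centred under the law tilted by $m^{X_n}$. Second and third moments of independent centred variables add. So the second choice of $g$ gives $\mathbb E[g(Y_n)m^{X_n}]=\Pi_n\Gamma$. The tilted moments of order at most two are $O(n)$, by (5). Therefore
$$\gamma=\frac{\Gamma}{(m-1)^3}.$$

Substituting into Theorem 1 gives the formula for $K$. For $m=2$ and $\nu=\delta_2$ we have $p_c=1/5$ and $\Gamma=24/5$, so $K=\frac{4\pi}5\log2$. ∎
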